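\documentclass[12pt]{amsart}
\usepackage{amssymb}

\title{Purity of the discriminant for minimal fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

1. \emph{Introduction.}
\smallskip

Let $f: X\to S$ be a proper surjective morphism of smooth complex varieties. Its \emph{discriminant} is the set of points of $S$ over which $f$ is not smooth. The \emph{purity conjecture}, sometimes called Lang's conjecture (\cite{mumford} \S I), predicted that for equidimensional $f$ this set is of pure codimension $1$. In relative dimension $0$ this is the theorem of Zariski--Nagata. In relative dimension $1$ it was proved by Dolgachev \cite{dolgachev}, Ramanujam \cite{ramanujam} and Simha \cite{simha}. In relative dimension $2$ Mumford and Ramanujam found it to be false. We prove it, in every relative dimension and without equidimensionality, for minimal fibrations (3.2) :
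\smallskip

\emph{If $\omega_X$ is semi-ample relative to $f$, the discriminant of $f$ is empty or of pure codimension $1$. In particular, $f$ is smooth as soon as it is smooth over the complement of a closed subset of codimension $\geq 2$ of $S$.}
\smallskip

This applies to all families of canonically polarized varieties, and all families of Calabi--Yau varieties, whose total space is smooth. It comes from a local theorem (3.1), in which $f$ need not be proper and nothing is assumed about $\omega_X$ : on a proper component of the critical locus where purity fails, \emph{every pluricanonical form vanishes}. Whenever the general fiber has a good minimal model, it follows that a failure of purity produces rational curves in the fibers (3.3).
\smallskip

Our starting point was Zong's principle \cite{zong} that non-uniruled abelian fibrations are almost non-degenerate, that is, are torsors under an abelian scheme over a stack lying above the base. In characteristic zero Zong passes from codimension $1$ to the whole base by Grothendieck's extension theorem for abelian schemes \cite{grothendieck}. For smooth $X$ and equidimensional $f$ we obtain the principle for arbitrary minimal fibers (5.2) :
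\smallskip

\emph{Let $S$ be merely normal, and let $f$ be equidimensional with connected fibers and with $\omega_X$ relatively semi-ample. If the reduced fibers of $f$ are smooth in codimension $1$ on $S$, then $X$ is smooth over a smooth Deligne--Mumford stack with coarse moduli space $S$.}
\smallskip

As far as we know, in relative dimension $\geq 2$ purity of the discriminant was available only in special situations : isolated singularities, abelian fibrations \cite{zong} and Lagrangian fibrations \cite{hwang_oguiso}. General bounds for the codimension of the critical locus in $X$ are given by K\"allstr\"om \cite{kallstrom}. The examples (3.8) show that one cannot drop the characteristic zero hypothesis or the smoothness of $X$, nor replace semi-ampleness by the non-uniruledness of the fibers. The case where $\omega_X$ is only relatively nef is proved here when the general fiber is of dimension $\leq 3$ or of general type. In the remaining cases it is reduced to abundance (3.7).
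\smallskip

The root covers and Koszul complexes of \S 2 are those of Viehweg--Zuo \cite{viehweg_zuo} and Popa--Schnell \cite{popa_schnell}, who combine them with positivity on a complete base. Here the base is local. We use instead cohomology with supports and Saito's theorem that the graded module of a Hodge module is Cohen--Macaulay, in an argument modeled on Hartshorne's connectedness theorem \cite{hartshorne}. Purity is proved in \S 3. In \S 4 we bound the volumes of fibers near a subset of codimension $2$, and \S 5 treats multiple fibers.
\smallskip

2. \emph{Critical loci, roots of sections and Koszul complexes.}
\smallskip

A \emph{variety} is a separated integral scheme of finite type over $\mathbf{C}$. Points are closed unless the contrary is said. For a morphism $f: X\to S$ of smooth varieties, the \emph{critical locus} $\mathrm{Crit}(f)$ is the closed set of points of $X$ where $df$ is not surjective, or equivalently where $f$ is not smooth. For $f$ proper, an invertible module $L$ on $X$ is \emph{$f$-semi-ample} if $f^*f_*L^N\to L^N$ is surjective for some $N\geq 1$.
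\smallskip

{\bf Lemma 2.1.} --- \emph{Let $X$ be a smooth variety, $L$ an invertible module, $\sigma\in\Gamma(X, L^N)$ and $x$ a point with $\sigma(x)\neq 0$.}
\smallskip

\emph{Then there exist a smooth quasi-projective variety $Y$, a proper surjective generically finite morphism $g: Y\to X$, a section $\tau\in\Gamma(Y, g^*L)$ with $\tau^N=g^*\sigma$, and a point $y$ above $x$ at which $g$ is \'etale.}

\begin{proof} The equation $\tau^N=\sigma$ defines in the total space of $L$ a finite $X$-scheme which is \'etale over $x$. Choose a point $y$ above $x$ and take the reduced irreducible component through $y$. Apply Chow's lemma (\cite{raynaud_gruson} I 5.7.14) and then resolution of singularities. Both can be done without modifying a smooth affine neighborhood of $y$.
\end{proof}

For the rest of this section $S$ is a smooth affine variety of dimension $m$ with \'etale coordinates $t_1,\dots, t_m$. Let
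\[R=\Gamma(S, \mathcal{O}_S)[\xi_1,\dots,\xi_m]\]
be the ring of functions on its cotangent bundle, graded by the degree in $\xi$. With a morphism $h: Z\to S$ from a smooth variety of dimension $n$ we associate the complex
\[K_Z=\big[\mathcal{O}_Z[\xi]\to\Omega^1_Z[\xi]\to\cdots\to\Omega^n_Z[\xi]\big],\]
placed in degrees $-n,\dots, 0$, whose differential is the exterior product with $\sum_i\xi_i\,h^*dt_i$. We give $\Omega^{n-j}_Z\xi^a$ the \emph{weight} $j+|a|$. The differential preserves the weight, so the hypercohomology groups of $K_Z$, with or without supports, are graded $R$-modules. The part of weight $0$ of $K_Z$ is $\omega_Z$, in degree $0$. Hence the part of weight $0$ of $\mathbf{H}^0(Z, K_Z)$ is $\Gamma(Z,\omega_Z)$.
\smallskip

{\bf Lemma 2.2.} --- \emph{a) Outside $\mathrm{Crit}(h)$, the complex $K_Z$ is exact in all weights $>n-m$.}
\smallskip

\emph{b) Let $z\in\mathrm{Crit}(h)$ and let $\alpha\in\Gamma(Z,\omega_Z)$ with $\alpha(z)\neq 0$. Then for every $k\geq 0$ there is a $P\in R_k$ such that $P\alpha\neq 0$ in $\mathbf{H}^0(Z, K_Z)$.}

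\begin{proof} \emph{a)} Where $h$ is smooth, complete the $h^*t_i$ to \'etale coordinates by functions $z_1,\dots, z_{n-m}$. Then $K_Z$ is the tensor product of the Koszul complex of the regular sequence $\xi_1,\dots,\xi_m$ with the exterior algebra on the $dz_j$. Its cohomology in degree $-j$ is $h^*\omega_S\otimes\Omega^{n-m-j}_{Z/S}$, which has weight $j\leq n-m$.
\smallskip

\emph{b)} Choose $\eta\in\mathbf{C}^m-\{0\}$ such that $\sum_i\eta_i\,h^*dt_i$ vanishes at $z$. Evaluation at $z$ and at $\xi=\eta$ kills the image of the differential. It is therefore a morphism of complexes from $K_Z$ to the skyscraper sheaf $\omega_Z\otimes\mathbf{C}(z)$. It sends $P\alpha$ to $P(\eta)\alpha(z)$ for $P\in\mathbf{C}[\xi]$. Take $P$ homogeneous of degree $k$ with $P(\eta)\neq 0$.
\end{proof}

{\bf Theorem 2.3} (Saito). --- \emph{Assume $h$ projective. Then $M=\mathbf{H}^0(Z, K_Z)$ is a finitely generated $R$-module, and its localization at every maximal ideal of its support is Cohen--Macaulay of dimension $m$.}

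\begin{proof} By Laumon's formula (\cite{laumon} 2.3.2), $Rh_*K_Z$ is, up to a shift of the grading, the graded complex of the filtered direct image $h_+(\omega_Z, F)$. By \cite{saito} 5.3.1 this direct image is strict and its cohomology modules underlie Hodge modules. So $M$ is the graded module of a Hodge module on $S$ (cf. \cite{popa_schnell_gv} 2.11). Such a module is Cohen--Macaulay by \cite{saito} 5.1.13. Its support is the characteristic variety of a holonomic module, which is of pure dimension $m$.
\end{proof}

{\bf Lemma 2.4.} --- \emph{Assume $h$ projective and surjective, and let $M=\mathbf{H}^0(Z, K_Z)$. Let $\Sigma\subset S$ be closed of codimension $\geq 2$ and let $k\geq 1$.}
\smallskip

\emph{Then every $R$-linear map $\varphi: R_{\geq k}\to M$ which preserves weights and vanishes over $S-\Sigma$ is zero.}

\begin{proof} Let $\mathfrak{a}\subset R$ be generated by the ideal of $\Sigma$, let $\mathfrak{b}=(\xi_1,\dots,\xi_m)$ and let $I=\mathfrak{a}+\mathfrak{b}$. Since $\dim R/I\leq m-2$, (2.3) gives
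\[H^0_I(M)=H^1_I(M)=0.\]
Let $M'\subset M$ be the graded submodule of elements killed by a power of $\mathfrak{a}$. The map $\varphi$ takes its values in $M'$. The quotient $M/M'$ has no $\mathfrak{a}$-torsion, so $H^0_I(M/M')=0$. The long exact sequence then gives $H^0_I(M')=H^1_I(M')=0$.
\smallskip

As $M'$ is killed by a power of $\mathfrak{a}$, these two groups are $H^0_{\mathfrak{b}}(M')$ and $H^1_{\mathfrak{b}}(M')$. Hence $\mathrm{Ext}^i_R(R/\mathfrak{b}^k, M')=0$ for $i=0, 1$, and
\[M'\to\mathrm{Hom}_R(\mathfrak{b}^k, M')\]
is an isomorphism of graded modules. Since $\mathfrak{b}^k=R_{\geq k}$, the map $\varphi$ is the multiplication by an element $e\in M'$ of weight $0$. This $e$ is a section of $\omega_Z$ which vanishes on the non-empty open set $h^{-1}(S-\Sigma)$. So $e=0$.
\end{proof}

3. \emph{Purity of the critical locus and of the discriminant.}
\smallskip

{\bf Theorem 3.1.} --- \emph{Let $f: X\to S$ be a dominant morphism of smooth varieties and $C$ an open and closed subset of $\mathrm{Crit}(f)$. Assume that $C$ is proper over $S$ and that $f(C)$ is of codimension $\geq 2$ in $S$.}
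\smallskip

\emph{Then, for every $N\geq 1$, every section of $\omega_X^N$ vanishes at every point of $C$.}
\smallskip

{\bf Theorem 3.2.} --- \emph{Let $f: X\to S$ be a proper surjective morphism of smooth varieties such that $\omega_X$ is $f$-semi-ample.}
\smallskip

\emph{Then the image of each connected component of $\mathrm{Crit}(f)$ is of pure codimension $1$ in $S$. In particular, the discriminant of $f$ is empty or of pure codimension $1$.}
\smallskip

{\bf Theorem 3.3.} --- \emph{Let $f: X\to S$ be a projective surjective morphism of smooth varieties with connected fibers. Assume that the very general fiber is uniruled or has a good minimal model.}
\smallskip

\emph{Then }:
\smallskip

\emph{a) If $\omega_X$ is $f$-nef, the conclusion of $(3.2)$ holds.}
\smallskip

\emph{b) Let $s$ be a point of $S$ near which the discriminant is of codimension $\geq 2$. Then each critical point of $f$ in $X_s$ lies on a rational curve contained in $X_s$.}
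\smallskip

3.4. \emph{Proof of} (3.1).
\smallskip

Suppose that $\sigma\in\Gamma(X,\omega_X^N)$ does not vanish at a point $x\in C$. Replace $S$ by an affine neighborhood of $f(x)$ with \'etale coordinates, and remove from $X$ the closed set $\mathrm{Crit}(f)-C$. We then have $C=\mathrm{Crit}(f)$, and the notations of \S 2 apply. Put $\Sigma=f(C)$, $n=\dim X$ and $k=n-m+1$.
\smallskip

--- \emph{Extraction of a root of $\sigma$ }:
\smallskip

Take $g: Y\to X$, $\tau$ and $y$ as in (2.1), with $L=\omega_X$. By resolution of singularities, $Y$ is a dense open subset of a smooth variety $Z$ with a projective morphism $h: Z\to S$ extending $fg$. This $h$ is surjective. The set $D=g^{-1}(C)$ is proper over $S$, so it is closed in $Z$.
\smallskip

Let $K'=K_X\otimes\omega_X^{-1}$, a complex whose term of degree $0$ is $\mathcal{O}_X[\xi]$. Multiplication by $\tau$, followed by the pull-back of forms, defines maps
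\[g^*(\Omega^j_X\otimes\omega_X^{-1})\to g^*\Omega^j_X\to\Omega^j_Y.\]
The differentials of our complexes are $\mathcal{O}$-linear, so these maps form a morphism of graded complexes $g^*K'\to K_Y$. It sends $1$ to a section $\alpha\in\Gamma(Y,\omega_Y)$. We have $\alpha(y)\neq 0$, because $\tau(y)\neq 0$ and $g$ is \'etale at $y$.
\smallskip

--- \emph{The classes $P\alpha$ extend to $Z$, with supports above $\Sigma$ }:
\smallskip

By (2.2) \emph{a)}, $K'$ is exact on $X-C$ in weights $\geq k$. Thus
\[\mathbf{H}^0_C(X, K')_{\geq k}\to\mathbf{H}^0(X, K')_{\geq k}\]
is an isomorphism of graded $R$-modules. For $P\in R_{\geq k}$, lift the class $P\cdot 1$ through this isomorphism. Let $\varphi(P)$ be the image of the lift under
\[\mathbf{H}^0_C(X, K')\to\mathbf{H}^0_D(Y, K_Y)=\mathbf{H}^0_D(Z, K_Z)\to\mathbf{H}^0(Z, K_Z),\]
where the equality is excision. The map $\varphi$ is $R$-linear and preserves weights. It vanishes over $S-\Sigma$, since $h(D)\subset\Sigma$. By construction the restriction of $\varphi(P)$ to $Y$ is $P\alpha\in\mathbf{H}^0(Y, K_Y)$.
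\smallskip

--- \emph{Conclusion }:
\smallskip

By (2.4), $\varphi=0$. So $P\alpha=0$ in $\mathbf{H}^0(Y, K_Y)$ for all $P\in R_k$. But $y$ is a critical point of $fg$, since it lies above $x$. This contradicts (2.2) \emph{b)}.
\begin{flushright}
$\square$
\end{flushright}

3.5. \emph{Proof of} (3.2).
\smallskip

Let $C$ be a connected component of $\mathrm{Crit}(f)$. Its image is closed, and is distinct from $S$ by generic smoothness. Suppose that $f(C)$ has an irreducible component of codimension $\geq 2$. Replace $S$ by an affine open subset which meets this component and no other. What remains of $C$ is non-empty and satisfies the hypotheses of (3.1). But a power of $\omega_X$ is now generated by its global sections, which contradicts (3.1).
\begin{flushright}
$\square$
\end{flushright}

3.6. \emph{Proof of} (3.3).
\smallskip

If the very general fiber is uniruled, then $\omega_X$ is not $f$-nef, and by specialization every fiber is covered by rational curves. There is then nothing to prove.
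\smallskip

Assume that the very general fiber has a good minimal model. We may take $S$ affine. By \cite{hacon_xu} 2.12, $X$ has a good minimal model $X'$ over $S$. That is, $X'$ is terminal and projective over $S$, its canonical divisor is semi-ample, and on a common resolution $p: W\to X$, $q: W\to X'$ the canonical divisors satisfy
\[p^*\mathsf{K}_X=q^*\mathsf{K}_{X'}+F\]
with $F$ effective and $q$-exceptional.
\smallskip

\emph{a)} If $\omega_X$ is $f$-nef, then $F$ is $q$-nef, so $F=0$ by the negativity lemma (\cite{kollar_mori} 3.39). Hence $\omega_X$ is $f$-semi-ample and (3.2) applies.
\smallskip

\emph{b)} Shrink $S$ around $s$ so that the discriminant is of codimension $\geq 2$, and let $x\in X_s$ be a critical point. The pluricanonical forms of $X'$ give pluricanonical forms on $X$ with no common zero outside $p(\mathrm{Supp}\,F)$. So by (3.1) there is a point $w\in\mathrm{Supp}\,F$ with $p(w)=x$. Let $x'=q(w)$.
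\smallskip

Suppose that $p$ contracts $q^{-1}(x')$ to a point. By Zariski's Main Theorem $X'\dashrightarrow X$ is then a morphism near $x'$. As $X$ is smooth, its canonical forms pull back to regular forms on the smooth locus of $X'$ near $x'$. This gives $F\leq 0$ near $w$, which is absurd.
\smallskip

Hence $p(q^{-1}(x'))$ is a subset of $X_s$ which contains $x$ and is not a point. The fibers of a resolution of a terminal variety are rationally chain connected (\cite{hacon_mckernan} 1.5). Join $w$ by a chain of rational curves in $q^{-1}(x')$ to a point which does not lie above $x$. The first curve of the chain that $p$ does not contract has as image a rational curve of $X_s$ through $x$.
\begin{flushright}
$\square$
\end{flushright}

{\bf Remarks 3.7.} --- i) The hypothesis of (3.3) holds if the general fiber is of dimension $\leq 3$, by the minimal model program for threefolds, or of general type \cite{bchm}. If $\omega_X$ is $f$-nef, the hypothesis is the abundance conjecture for the very general fiber. A proof of abundance has been announced in \cite{openai}. We do not use it. Granting it, purity holds for every projective $f$ with connected fibers and with $\omega_X$ relatively nef. By the cone theorem this includes every such $f$ whose fibers contain no rational curves.
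\smallskip

ii) Let $V$ be a smooth projective variety and $\mathcal{E}$ a vector bundle generated by a space of sections $H$ whose general member has a zero. The variety $X=\{(v, e)\in V\times H: e(v)=0\}$ is smooth, and $\omega_X$ is the pull-back of $\omega_V\otimes\det\mathcal{E}$. So, if the latter is semi-ample, the members of $H$ which are not transversal to the zero section form a hypersurface or the empty set.
\smallskip

{\bf Examples 3.8.} --- i) \emph{Non-uniruled fibers do not suffice.} Let $W\to S=\mathbf{P}^5$ be the family of hyperplane sections of the Segre variety $\mathbf{P}^1\times\mathbf{P}^2$. It is flat and $W$ is smooth. Its discriminant, the set of $2\times 3$ matrices of rank $1$, is of codimension $2$. This is a counterexample of the kind described in \cite{mumford}. Now embed $\mathbf{P}^1\times\mathbf{P}^2$ in a smooth projective variety $V$ of general type, and let $X$ be the blow-up of $V\times S$ along $W$. Then $X$ is smooth and flat over $S$, and $X_s$ is the blow-up of $V$ along $W_s$. Every fiber is thus integral and of general type. Where $W_s$ is singular it has local equations $z_1z_2=w_1=\cdots=w_c=0$, and $X_s$ has a singular chart $z_1z_2=w_1u$. So the discriminant is unchanged.
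\smallskip

ii) \emph{Theorems $(3.1)$ and $(3.2)$ fail in every characteristic $p>0$.} Let $A\to\mathbf{P}^1$ be Moret-Bailly's pencil of abelian surfaces \cite{moret_bailly}, for which $\omega_{A/\mathbf{P}^1}$ is the pull-back of $\mathcal{O}(p-1)$. Let $B\to\mathbf{P}^1$ be the blow-up of $\mathbf{A}^2$ at the origin, for which $\omega_B$ is the pull-back of $\mathcal{O}(-1)$. Then $X=A\times_{\mathbf{P}^1}B$ is smooth, and $\omega_X$, the pull-back of $\mathcal{O}(p-2)$, is generated by global sections. Yet the discriminant of $X\to\mathbf{A}^2$ is the origin.
\smallskip

iii) \emph{The smoothness of $X$ is needed.} Let $\Gamma\subset\mathbf{P}^{10}$ be the projective cone over the Grassmannian $G(2, 5)\subset\mathbf{P}^9$, with cone coordinate $w$. The dual variety of $G(2, 5)$ is of codimension $3$. So three general linear forms $\ell_1,\ell_2,\ell_3$ on $\mathbf{P}^9$ span a net with no tangent hyperplane. Near $0\in\mathbf{A}^3$, the family
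\[X'=\{\ell_i=t_iw,\ i=1, 2, 3\}\subset\Gamma\times\mathbf{A}^3\to\mathbf{A}^3\]
is therefore flat, and smooth except at the vertex of the central fiber. One has $\omega_{X'}=\mathcal{O}(-3)$. Let $X$ be the double cover of $X'$ branched along a general hypersurface of degree $8$. Near $0$ it is a flat family of fourfolds with $\omega_X=\mathcal{O}(1)$ and with discriminant $\{0\}$. Its total space has just two singular points, both Gorenstein.
\smallskip

4. \emph{Volumes of fibers near a subset of codimension two.}
\smallskip

A section $\rho$ of the $N$-th power of the canonical bundle of a complex manifold defines on it a measure $|\rho|^{2/N}$. The next result does not assume that the family extends over $\Sigma$.
\smallskip

{\bf Proposition 4.1.} --- \emph{Let $T$ be a smooth variety, $\Sigma$ a closed subset of codimension $\geq 2$ and $V=T-\Sigma$. Let $X$ be a variety, $q: X\to V$ a smooth proper morphism of relative dimension $d$, and $\rho\in\Gamma(X,\omega_{X/V}^N)$.}
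\smallskip

\emph{Then the function
\[v(t)=\int_{X_t}|\rho|^{2/N}\]
is bounded on $B\cap V$ for every compact subset $B$ of $T(\mathbf{C})$.}

\begin{proof} We may assume that $\rho\neq 0$ and that $T$ is affine with \'etale coordinates $t_1,\dots, t_m$. Take $g: Y\to X$ and $\tau$ as in (2.1), for $L=\omega_{X/V}$ and the section $\rho$. Put $h=qg$, and let $V^o\subset V$ be a dense Zariski open set over which $h$ is smooth. Give $Y$ the K\"ahler metric induced by a projective embedding.
\smallskip

On $V^o$ consider the Hodge bundles $E^j=R^jh_*\Omega^{d-j}_{Y/V}$, with the $L^2$ norm of harmonic representatives. Let $\theta_i: E^j\to E^{j+1}$ be the cup product with the Kodaira--Spencer class of $\partial/\partial t_i$. The $\theta_i$ commute with one another and preserve primitive classes. The section $\tau$ defines a section $\alpha$ of $E^0$, which is primitive. For a multi-index $a$, put $\alpha_a=\theta^a\alpha$. It is a holomorphic primitive section of $E^{|a|}$, and it is zero if $|a|>d$.
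\smallskip

Over a dense Zariski open set, $\|\alpha(t)\|^2$ is a fixed positive multiple of $v(t)$, and $v$ is continuous on $V$. It therefore suffices to show that each $\|\alpha_a\|$ is bounded near every point of $T$.
\smallskip

--- \emph{Each $\|\alpha_a\|$ is bounded near every point of $V$ }:
\smallskip

Put $j=|a|$. Lift the vector fields $\partial/\partial t_i$ to $C^{\infty}$ vector fields $\zeta_i$ of type $(1, 0)$ on $X$. The forms $\overline{\partial}\zeta_i$ take their values in $T_{X/V}$, and on each fiber they represent the Kodaira--Spencer classes of $q$. Their product with exponents $a$ is a $(0, j)$-form with values in
\[\Lambda^jT_{X/V}=\Omega^{d-j}_{X/V}\otimes\omega_{X/V}^{-1}.\]
By a $C^{\infty}$ splitting, lift it to a form $\mu_a$ with values in $\Omega_X^{d-j}\otimes\omega_{X/V}^{-1}$. Then $\beta_a=\tau\cdot g^*\mu_a$ is a $C^{\infty}$ form of type $(d-j, j)$ on the whole of $Y$.
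\smallskip

The maps $\theta_i$ are the components of the connecting homomorphisms of the exact sequences
\[0\to h^*\Omega^1_V\otimes\Omega^{r-1}_{Y/V}\to\Omega^r_Y/(h^*\Omega^2_V\wedge\Omega_Y^{r-2})\to\Omega^r_{Y/V}\to 0\]
over $V^o$. Pull-back by $g$ and multiplication by $\tau$ map the corresponding sequences for $q$, twisted by $\omega_{X/V}^{-1}$, to these. Hence, for $t\in V^o$, the restriction $\beta_a|Y_t$ is a Dolbeault representative of $\alpha_a(t)$, up to a non-zero factor depending only on $a$. The harmonic representative has the least $L^2$ norm, so
\[\|\alpha_a(t)\|^2\leq\mathrm{const}\cdot\mathrm{vol}(Y_t)\cdot\sup_{Y_t}|\beta_a|^2.\]
The volume of $Y_t$ is constant on $V^o$, and $h$ is proper over $V$. The assertion follows.
\smallskip

--- \emph{Each $\|\alpha_a\|$ is bounded near every point of $\Sigma$ }:
\smallskip

We use descending induction on $|a|$, the case $|a|>d$ being trivial. On primitive classes the $L^2$ metric is the Hodge metric. For a holomorphic primitive section $u$ of $E^j$ and a constant vector field $\eta$, Griffiths' curvature formula (\cite{griffiths} 5.2) gives
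\[\partial_{\eta}\overline{\partial}_{\eta}\|u\|^2=\|\nabla_{\eta}u\|^2+\|\theta_{\eta}^*u\|^2-\|\theta_{\eta}u\|^2\geq-\|\theta_{\eta}u\|^2.\]
Let $B$ be a coordinate ball around the given point such that all the $\|\theta_i\alpha_a\|$ are bounded on $B\cap V^o$. For a large constant $c$, the function
\[\psi=\|\alpha_a\|^2+c\sum_i|t_i|^2\]
is then plurisubharmonic on $B\cap V^o$. By the preceding step it is bounded near each point of $B-\Sigma$, so it extends to a plurisubharmonic function on $B-\Sigma$. A plurisubharmonic function extends across an analytic set of codimension $\geq 2$ \cite{grauert_remmert}. So $\psi$ extends to a plurisubharmonic function on $B$, and is locally bounded above.
\end{proof}

5. \emph{Almost smooth fibrations.}
\smallskip

{\bf Definition 5.1.} --- \emph{Let $f: X\to S$ be a proper surjective morphism with connected fibers from a smooth variety to a normal variety. We call $f$ almost smooth if it factors as $X\to E\to S$, where }:
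\smallskip

\emph{a) $E$ is a smooth separated Deligne--Mumford stack with coarse moduli space $S$, and $E\to S$ is an isomorphism over a dense open set.}
\smallskip

\emph{b) $X\to E$ is smooth and proper.}
\smallskip

The stack $E$ plays the role of the ramification stack of \cite{zong} \S 3. Given such a factorization, $X\times_EX$ is smooth over $X$ with connected fibers, and is finite over $X\times_SS\times_SX=X\times_SX$. It is therefore the normalization $X_1$ of the component of $X\times_SX$ which dominates $S$. So $E=[X/X_1]$ is unique, and $S$ is the cokernel of $X_1\rightrightarrows X$ in the category of algebraic spaces (compare \cite{zong} 5.12).
\smallskip

\'Etale locally on $S$ one has $E=[T/G]$, with $T$ smooth and $G$ finite, and $X$ is the quotient of a smooth $T$-scheme by a free action of $G$. Thus an almost smooth morphism is equidimensional, all its reduced fibers are smooth, and its base has quotient singularities.
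\smallskip

{\bf Theorem 5.2.} --- \emph{Let $f: X\to S$ be a proper surjective equidimensional morphism with connected fibers from a smooth variety to a normal variety. Assume that $\omega_X$ is $f$-semi-ample and that, over the generic point of each prime divisor of $S$, the reduced fiber of $f$ is regular.}
\smallskip

\emph{Then $f$ is almost smooth. In particular, every reduced fiber of $f$ is smooth and $S$ has quotient singularities.}
\smallskip

For abelian fibrations the hypothesis in codimension $1$ follows from the absence of uniruled components, by \cite{zong} 4.10. For other fibers it does not, as the degenerations of curves to irreducible nodal curves already show.
\smallskip

5.3. \emph{Proof of} (5.2).
\smallskip

Let $m=\dim S$ and let $d$ be the dimension of the fibers.
\smallskip

--- \emph{The stack in codimension $1$ }:
\smallskip

By the hypothesis and generic smoothness, there is a smooth open set $U\subset S$, with complement of codimension $\geq 2$, having the following property. The discriminant of $X_U\to U$ is a disjoint union of smooth prime divisors $D_i$, and each $F_i=f^{-1}(D_i)_{\mathrm{red}}$ is smooth over $D_i$. The fibers being connected, $F_i$ is irreducible, and $f^*D_i=e_iF_i$ for an integer $e_i$. Since $f$ is equidimensional, $X-X_U$ is of codimension $\geq 2$ in $X$.
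\smallskip

Let $\mathcal{U}\to U$ be the stack of $e_i$-th roots of the $D_i$. The divisors $F_i$ define a proper morphism $X_U\to\mathcal{U}$. This morphism is smooth. Indeed, \'etale locally along $F_i$, an equation of $D_i$ pulls back to $z^{e_i}$, where $z$ is an equation of $F_i$, and $F_i\to D_i$ is smooth. Let $\Delta$ be the closure in $S$ of $\sum_i(1-1/e_i)D_i$. If $N$ is divisible by all the $e_i$, then $\omega_{\mathcal{U}}^N$ is the pull-back of $\mathcal{O}_U(N(\mathsf{K}_S+\Delta))$.
\smallskip

--- \emph{Reduction to a local statement }:
\smallskip

It suffices to show that $f$ is almost smooth over an \'etale neighborhood of each point $s\in S$. For then both projections $X_1\to X$ are smooth and proper, as normalization commutes with \'etale base change. The local groupoid structures on $X_1$ glue, because they are determined over the generic point of $S$. The stack $[X/X_1]$ is then as required.
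\smallskip

Fix $s$, and fix a smooth point $x$ of $(X_s)_{\mathrm{red}}$. From now on we replace $S$ by connected affine \'etale neighborhoods of $s$ whenever necessary.
\smallskip

--- \emph{The volumes of the fibers near $s$ are bounded }:
\smallskip

Choose functions $u_1,\dots, u_d$ on a neighborhood of $x$ in $X$ which vanish at $x$ and restrict to local coordinates on $(X_s)_{\mathrm{red}}$. Their common zero locus is smooth of dimension $m$ at $x$, and meets $X_s$ in the isolated point $x$. After an \'etale base change, a neighborhood $T_0$ of $x$ in this locus is a smooth variety, finite and surjective over $S$ (EGA IV 18.12.1). By taking norms one sees that every Weil divisor on $S$ is $\mathbf{Q}$-Cartier (\cite{kollar_mori} 5.16).
\smallskip

We can therefore choose an integer $N$ divisible by the $e_i$, a generator $\nu$ of $\mathcal{O}_S(N(\mathsf{K}_S+\Delta))$ and a section $\sigma\in\Gamma(X,\omega_X^N)$ with $\sigma(x)\neq 0$. Put
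\[\rho=\sigma/\nu\in\Gamma(X_U,\omega^N_{X_U/\mathcal{U}}).\]
For $s'$ in $U^o=U-\bigcup_iD_i$, let $v(s')$ be the integral of $|\rho|^{2/N}$ over $X_{s'}$.
\smallskip

The inclusion $T_0\subset X$ gives a morphism $T_{0, U}\to\mathcal{U}$. The fiber product $X_U\times_{\mathcal{U}}T_{0, U}$ is a variety, smooth and proper over $T_{0, U}$, and $T_0-T_{0, U}$ is of codimension $\geq 2$. Apply (4.1) to the pull-back of $\rho$. As $T_0\to S$ is finite and surjective, we find that $v$ is bounded near $s$.
\smallskip

--- \emph{There is a slice which is \'etale over $\mathcal{U}$ }:
\smallskip

The quotient
\[J=(du_1\wedge\cdots\wedge du_d)^{\otimes N}/\rho\]
is a regular function on the intersection of $X_U$ with a neighborhood of $x$. So it extends to this neighborhood. At a point of $X_U$ it is non-zero exactly when the morphism to $\mathcal{U}\times\mathbf{A}^d$ defined by $f$ and $u$ is \'etale. We claim that $J$ does not vanish identically on $X_s$ near $x$.
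\smallskip

Suppose that it does. The point $x$ is isolated in its fiber under $(f, u)$. So there are an arbitrarily small analytic neighborhood $W$ of $x$, a connected analytic neighborhood $S_1$ of $s$ and a ball $B\subset\mathbf{C}^d$ such that $(f, u): W\to S_1\times B$ is finite. This map is surjective, since $S_1\times B$ is normal, connected and of the same dimension as $W$. For $s'\in S_1\cap U^o$ we get
\[0<\int_B|du_1\wedge\cdots\wedge du_d|^2\leq\int_{W\cap X_{s'}}|J|^{2/N}|\rho|^{2/N}\leq v(s')\sup_{W\cap X_{s'}}|J|^{2/N}.\]
If $W$ is small enough, $J$ vanishes on $\overline{W}\cap X_s$, and the supremum tends to $0$ as $s'$ tends to $s$. Since $v$ is bounded, this is a contradiction.
\smallskip

Choose $x'\in X_s$ such that $J(x')\neq 0$, so close to $x$ that the $u_i-u_i(x')$ are still local coordinates on $(X_s)_{\mathrm{red}}$. Consider the locus where $u=u(x')$ and $J\neq 0$. After an \'etale base change, a neighborhood $T$ of $x'$ in it is a smooth variety, finite over $S$, with $x'$ as its only point above $s$. By the choice of $x'$, the morphism $T_U\to\mathcal{U}$ is \'etale. It is also finite.
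\smallskip

--- \emph{The slice is a Galois cover }:
\smallskip

Over the strict henselization of $S$ at $s$, the scheme $T$ becomes regular and strictly local. There $T_U$ is simply connected, by the theorem of Zariski--Nagata (SGA 2 X 3.4). So it is the universal covering of $\mathcal{U}$, and in particular is Galois. Thus, after one more \'etale base change, $T_U\to\mathcal{U}$ is a torsor under a finite group $G$. The action of $G$ extends to $T$, which is the normalization of $S$ in $T_U$, and $S=T/G$.
\smallskip

--- \emph{Conclusion }:
\smallskip

The $G$-torsor $Y_U=X_U\times_{\mathcal{U}}T_U$ over $X_U$ extends to a $G$-torsor $Y$ over $X$, again by Zariski--Nagata. This $Y$ is a smooth variety. As $T$ is affine and $Y-Y_U$ is of codimension $\geq 2$, the projection $Y_U\to T_U$ extends to a $G$-equivariant $S$-morphism $Y\to T$. This morphism is proper and surjective, and it is smooth over $T_U$. The module $\omega_Y$ is the pull-back of $\omega_X$, so it is semi-ample relative to $T$.
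\smallskip

By (3.2), $Y\to T$ is smooth. Hence
\[X=[Y/G]\to[T/G]\to S\]
is a factorization as in (5.1).
\begin{flushright}
$\square$
\end{flushright}

5.4. \emph{Question }:
\smallskip

Does (3.2) remain true if, instead of assuming $X$ smooth, one assumes that $f$ is flat, generically smooth and locally of complete intersection? The singularities in (3.8) iii) are not complete intersections.
\smallskip

\end{document}
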